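\documentclass[11pt]{amsart}

\usepackage{fullpage}
\usepackage{amsthm, amsmath, amssymb, mathtools}
\usepackage[mathscr]{eucal}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{prop}[equation]{Proposition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\eps}{\epsilon}
\newcommand{\rot}{\mathsf{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\crest}{\mathscr{C}}
\newcommand{\Hin}{H^{\mathrm{in}}}
\newcommand{\Hout}{H^{\mathrm{out}}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title{Sums of embedded minimal surfaces in the round three-sphere}
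\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider any finite list of closed embedded minimal surfaces in the round three-sphere, not all congruent, whose Jacobi fields are all induced by rotations. We prove that the surfaces can be rotated so that their sum is a varifold limit of closed embedded minimal surfaces. Nothing is assumed about symmetry, transversality, or triple points. For two surfaces the limiting position minimizes an explicit weighted length of the intersection, and the minimum determines the leading correction to the area. We show that a minimizing pair is always transverse. We also identify a variational property, weaker than nondegeneracy, which suffices for gluing and is inherited by the glued surfaces, so that the construction can be repeated indefinitely.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{KWlow} N. Kapouleas and D. Wiygul produced closed embedded minimal surfaces in the round sphere $\Sph^3$ which desingularize three pairwise orthogonal Clifford tori, and they identified those of high genus with surfaces they had obtained by gluing in \cite{KWtor}. Earlier, Lawson \cite{Lawson} had in effect desingularized great spheres through a common circle, and Choe and Soret \cite{CS} Clifford tori through a common pair of circles. In each case the ingredients are spheres or tori, they meet along circles, and the construction depends on a symmetry group whose order grows with the genus.

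Kapouleas has announced a desingularization theorem without symmetry (\cite[Theorem F]{KapClay}, \cite[Theorem 3.1]{KapSurvey}). It requires transverse intersections, no triple points, no Jacobi fields on the given surfaces, and no Dirichlet Jacobi fields on the pieces into which they cut one another. In $\Sph^3$ the third condition always fails, since each surface can be rotated separately; see \cite[Section 8]{KWtor} for its use under imposed symmetries. This leaves the question of which collections of minimal surfaces in $\Sph^3$ can be desingularized, and in which relative position.

Call a closed embedded minimal surface in $\Sph^3$ \emph{nondegenerate modulo rotations} if each of its Jacobi fields is the normal component of a Killing field. Great spheres and Clifford tori have this property, and so do all the Lawson surfaces $\xi_{g,1}$, by \cite{KWindex}. We show that such surfaces can be added to one another.

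\begin{thm}[Sums of minimal surfaces]
\label{thm:sums}
Let $\Sigma_1,\dots,\Sigma_n$ be closed embedded minimal surfaces in $\Sph^3$, each nondegenerate modulo rotations. Repetitions are allowed, but assume that the surfaces are not all congruent. Then for every sufficiently large $\gamma$ there is a closed embedded minimal surface $M_\gamma\subset\Sph^3$ of genus $\gamma$, such that every subsequence of $(M_\gamma)$ has a further subsequence converging as varifolds to
\[
\rot_1\Sigma_1+\dots+\rot_n\Sigma_n
\qquad\text{for some }\rot_1,\dots,\rot_n\in SO(4).
\]
\end{thm}

The rotations are selected by the construction and cannot be prescribed in it. To describe the selection we define, for $\kappa\in[-1,1]$ and for distinct minimal surfaces with unit normals $\nu_1,\nu_2$,
\begin{equation}
\label{energy}
\Lambda(\kappa):=2\pi\sum_{\pm}(1\pm\kappa)\log\frac{2}{1\pm\kappa},
\qquad
\cE(\Sigma_1,\Sigma_2):=\int_{\Sigma_1\cap\Sigma_2}\sqrt{\Lambda(\langle\nu_1,\nu_2\rangle)}\,ds,
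\end{equation}
with $\Lambda(\pm1)=0$.

\begin{thm}[Position and area for two surfaces]
\label{thm:two}
Let $n=2$ in Theorem \ref{thm:sums}. The function $\rot\mapsto\cE(\Sigma_1,\rot\Sigma_2)$ attains a minimum $\cE_*>0$ on $SO(4)$, and at every minimizer the two surfaces are transverse. The $M_\gamma$ can be chosen so that every limit is a minimizing pair, the convergence is smooth away from the intersection, and
\[
\abs{M_\gamma}=\abs{\Sigma_1}+\abs{\Sigma_2}-\frac{\cE_*^2}{4\pi^2\gamma}+o(1/\gamma).
\]
\end{thm}

Even for a great sphere and a Clifford torus the minimizing position is oblique (see the end of Section \ref{sec:transversality}). The method also gives the following.

\begin{cor}[The set of areas]
\label{cor:areas}
The set of areas of closed embedded minimal surfaces in $\Sph^3$ has accumulation points of every finite order: its $n$th derived set contains $2\pi^2+4\pi n$.
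\end{cor}

The proof has three parts. In Section \ref{sec:transversality} we show that the logarithm in $\Lambda$ prevents $\cE$ from having a local minimum at a tangential intersection. In Sections \ref{sec:scherk}--\ref{sec:linear} we glue Scherk towers into a family of transverse pairs, leaving a finite-dimensional problem governed by $\cE$. In Section \ref{sec:sums} we solve that problem by maximizing area. We do not know whether the resulting surfaces are nondegenerate modulo rotations, because their handles can slide at almost no cost. However, the fact that they are maximizers is enough to glue them again. Surfaces are thus added one at a time, on ever smaller scales, and no model for a triple point or a tangency is needed.

Several ingredients come from earlier work. Gluing with Scherk towers goes back to Kapouleas \cite{KapJDG} and Traizet \cite{Traizet}; substitute kernels and the obstruction along the curve of intersection are discussed in \cite{KapClay,KapSurvey}. The decomposition of a tower into hemispheres follows Montiel and Ros \cite{MR}. The conservation law \eqref{flux} is modeled on Whitham's for modulated wave trains \cite{Whitham}. Approximation to high order and the variational treatment of a reduced problem are familiar from, for example, \cite{MMP,PX}. Up to normalization, $\Lambda$ occurs in the expansions of Heller, Heller, and Traizet \cite{HHT} for the Lawson surfaces and their deformations. We do not use the announced theorem of \cite{KapClay,KapSurvey}.

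The proofs of the three results above are given at the end of Section \ref{sec:sums}.

\section{Notation and conventions}

For a surface $M$ in $\Sph^3$ with unit normal $\nu$ we write $\abs M$ for its area, $A$ for its second fundamental form, and $H\nu$ for its mean curvature vector. The linearization of $H$ along normal graphs is $L_M:=\Delta+\abs A^2+2$, and
\[
Q_M(u,w):=\int_M\langle\nabla u,\nabla w\rangle-(\abs A^2+2)uw .
\]
In a flat ambient space we use the same notation without the term $2$. If $M$ is minimal, $d(M)$ is the sum of its index and nullity. Orthogonality and the unadorned norm $\norm\cdot$ refer to $L^2$. The \emph{velocity} of a family of surfaces means its normal velocity. Unless varifolds are mentioned, surfaces are close when one is a smoothly small normal graph over the other. We recall that any two closed minimal surfaces in $\Sph^3$ meet \cite{Frankel}, so that embedded ones are connected.

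We fix a smooth $\psi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1/2]$ and supported in $[0,1)$. The letters $C,c$ denote positive constants independent of the small parameter at hand.

\section{Transversality of minimizing pairs}
\label{sec:transversality}

\begin{prop}[Tangential intersections do not minimize]
\label{no_tangency}
Let $\Sigma_1\neq\Sigma_2$ be closed embedded minimal surfaces in $\Sph^3$ which are tangent somewhere. There is a one-parameter group of rotations $\rot_t$ such that $E(t):=\cE(\Sigma_1,\rot_t\Sigma_2)$ satisfies $E(t)+E(-t)<2E(0)$ for all small $t>0$.
\end{prop}

\begin{proof}
Near a point of tangency the surfaces are graphs whose difference solves a linear elliptic equation and, by analyticity, does not vanish to infinite order. Its leading term is a homogeneous harmonic polynomial of some degree $k\geq2$. In particular there are finitely many such points, and we let $\rot_t$ be the flow of a Killing field transverse to $\Sigma_2$ at all of them. By a partition of unity, $E$ is the sum of a function smooth near $t=0$ and one term $I(t)$ for each point of tangency.

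Near such a point $\rot_t\Sigma_2=\{h=t\}$ for a smooth function $h$ with ambient gradient $Dh\neq0$. In a suitable normal coordinate $w\in\mathbb C$ on $\Sigma_1$, with $\rho:=\abs w$, we have
\begin{equation}
\label{taylor}
h=c_0\operatorname{Re}w^k+O(\rho^{k+1}),\qquad
\abs{\nabla h}=c_0k\rho^{k-1}(1+O(\rho)),\qquad
\Delta h=O(\rho^{k-1}),
\end{equation}
where $c_0>0$. Rescaling dyadic annuli, we see that each level set of $h$ has length at most $Cr$ in $\{\rho\leq r\}$, and that $\{h=t\}$ has length at least $c\abs t^{1/k}$ in an annulus where $\rho$ is comparable to $\abs t^{1/k}$.

The sine of the angle of intersection is $q=a\abs{\nabla h}$, where $a:=1/\abs{Dh}$. By \eqref{energy} the integrand of $\cE$ is $q\Psi(q)$, where $\Psi^2=f_1(q^2)\log(1/q)+f_2(q^2)$ with $f_1,f_2$ analytic near $0$ and $f_1(0)=2\pi$. So for small $q$
\begin{equation}
\label{Psi}
q\Psi'(q)\leq-\frac{c}{\sqrt{\log(1/q)}},\qquad
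\abs{(q\partial_q)^j\Psi}\leq C\log(1/q)\quad(j=0,1,2).
\end{equation}
With $\chi$ a cutoff of small support, equal to $1$ near $w=0$, we have $I(t)=\int_{\{h=t\}}\chi a\Psi(q)\abs{\nabla h}$. This function is continuous, and for $t\neq0$ the divergence theorem gives
\[
I'(t)=\int_{\{h=t\}}\frac{\Div(\chi a\Psi\nabla h)}{\abs{\nabla h}}
=\int_{\{h=t\}}\Psi\,\frac{\Div(\chi a\nabla h)}{\abs{\nabla h}}+\chi a\,q\Psi'(q)\,\partial_{\mathbf n}\log q,
\]
where $\mathbf n:=\nabla h/\abs{\nabla h}$. By \eqref{taylor}, $\partial_{\mathbf n}\rho=h/(c_0\rho^k)+O(\rho)$, and so $\partial_{\mathbf n}\log q=(k-1)h/(c_0\rho^{k+1})+O(1)$. Both this last remainder and $\Div(\chi a\nabla h)/\abs{\nabla h}$ are smooth in polar coordinates up to $\rho=0$. Hence
\begin{equation}
\label{Iprime}
I'(t)=\frac{(k-1)t}{c_0}\int_{\{h=t\}}\frac{\chi a\,q\Psi'(q)}{\rho^{k+1}}+\int_{\{h=t\}}G,
\qquad \abs G+\rho\abs{\nabla G}\leq C\log(1/\rho).
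\end{equation}
By \eqref{Psi} and the lower bound on length, the first term has sign opposite to $t$ and size at least $c/\sqrt{\log(1/\abs t)}$.

Now fix a small $t>0$, set $r:=t^{1/k}$, and split $G=G_1+G_2$ by a cutoff, with $G_1$ supported in $\{\rho\leq2r\}$ and $G_2$ in $\{\rho\geq r\}$. The integral of $G_1$ over any level set is $O(r\log(1/r))$. Summing over dyadic annuli,
\[
\Bigl|\frac{d}{d\tau}\int_{\{h=\tau\}}G_2\Bigr|
=\Bigl|\int_{\{h=\tau\}}\frac{\Div(G_2\mathbf n)}{\abs{\nabla h}}\Bigr|\leq Cr^{1-k}\log(1/r).
\]
Thus the second term of \eqref{Iprime} differs at $t$ and $-t$ by $O(t^{1/k}\log(1/t))$. Adding all contributions, we obtain $E'(t)-E'(-t)\leq-c/\sqrt{\log(1/t)}+O(t^\beta)$ for some $\beta>0$. This is negative for small $t$, and integration completes the proof.
\end{proof}

\begin{prop}[Minimizing pairs]
\label{minimizers}
Let $\crest_1,\crest_2$ be disjoint, nonempty, compact, $SO(4)$-invariant sets of closed embedded minimal surfaces. Then $\cE$ attains a positive minimum on $\crest_1\times\crest_2$, and the minimizers form a compact set of transverse pairs.
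\end{prop}

\begin{proof}
The integrand of $\cE$ is nonnegative and vanishes at tangencies, and compact arcs of transverse intersection persist under perturbation. So $\cE$ is lower semicontinuous, and its minimizers form a nonempty compact set. They are transverse by Proposition \ref{no_tangency}. The minimum is positive because the surfaces meet.
\end{proof}

As an example, take the torus $\{2^{-1/2}(e^{iu},e^{iv})\}$ and the great sphere with pole $(\cos\alpha,\sin\alpha)\in\mathbb C^2$. Every relative position occurs for some $\alpha\in[0,\pi/4]$. The intersection is $\cos u=-\tan\alpha\cos v$, on which $\langle\nu_1,\nu_2\rangle^2=2\sin^2\alpha\cos^2v$. It follows that $\cE$ is proportional to $1-\frac14(\frac1{\log2}-1)\alpha^2+O(\alpha^4)$, so the orthogonal position $\alpha=0$ does not minimize. Neither does the tangential position $\alpha=\pi/4$.

\section{The Scherk towers}
\label{sec:scherk}

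For $\kappa$ in a compact subset of $(-1,1)$ we equip $\R^2\times\R/2\pi\Z$ with the flat metric $g_\kappa$ and consider the quotient $S_\kappa$ of Scherk's singly periodic minimal surface:
\begin{equation}
g_\kappa:=dy_1^2+2\kappa\,dy_1dy_2+dy_2^2+dz^2,\qquad
S_\kappa:=\{\sinh y_1\sinh y_2+\kappa\cosh y_1\cosh y_2=\cos z\}.
\end{equation}
We write $\abs y:=\max(\abs{y_1},\abs{y_2})$ and recall some classical facts (see \cite{KapJDG}). For a fixed large $T$ the set $S_\kappa\cap\{\abs y\geq T\}$ consists of four \emph{wings}. On each, $t:=\abs y$ and $z$ are coordinates, and the remaining component of $y$ is called the \emph{height}. Numbering the wings cyclically, we have $y=t\mathbf d_j+\mathbf b_j+O(e^{-t})$ on the $j$th, where $\mathbf d_j\in\{\pm\partial_{y_1},\pm\partial_{y_2}\}$. The Gauss map is a conformal diffeomorphism onto $\Sph^2$ less four equatorial points $p_j$, obtained by turning $(-1)^j\mathbf d_j$ through a right angle, and it takes $\{0\leq z\leq\pi\}$ to a hemisphere. It turns $L$ into $\frac12\abs A^2(\Delta_{\Sph^2}+2)$, and $\abs A$ is comparable to $e^{-\abs y}$. The bounded Jacobi fields are therefore the \emph{translations}, spanned by $\nu_z:=\langle\partial_z,\nu\rangle$ and the $\nu_a:=\langle a,\nu\rangle$ with $a\in\R^2$.

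A smooth function, possibly depending on parameters, is \emph{decaying} if on the wings it and all its derivatives, including those in the parameters, are $O(e^{-\beta t})$ for every $\beta<1$. It is \emph{asymptotically affine} (or \emph{constant}) if on each wing it differs by a decaying function from an affine function of $t$ (or a constant).

\begin{prop}[Area defect]
\label{defect}
We have $\int_{S_\kappa}\nu_z^2=\Lambda(\kappa)$ and
\[
\abs{S_\kappa\cap\{\abs y\leq R\}}=2\pi\sum_{j=1}^4\bigl(R+\langle\mathbf b_j,\mathbf d_j\rangle\bigr)-\Lambda(\kappa)+O(e^{-R/2}).
\]
\end{prop}

\begin{proof}
Let $w$ be the stereographic projection of $\nu$ from a pole. The coordinates are harmonic, so up to constants $y=-\sum\mathbf d_j\log\abs{w-p_j}$ and $z=\pm\sum(-1)^j\arg(w-p_j)$. We have $2\nu_z^2=\abs{\nabla y}^2-\abs{\nabla z}^2$, and here we may replace $z$ by its harmonic conjugate. In Green's formula, outside small discs about the $p_j$, the divergent terms cancel and leave
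\[
\int\nu_z^2=-\pi\sum_{i\neq j}\bigl(\langle\mathbf d_i,\mathbf d_j\rangle-(-1)^{i+j}\bigr)\log\abs{p_i-p_j}.
\]
The four ordered pairs of opposite wings each contribute $-2\log2$ to the sum. For each sign, four ordered pairs of adjacent wings each contribute $\frac12(1\pm\kappa)\log(2\pm2\kappa)$. This gives the first claim. The second follows by integrating $\Div_{S_\kappa}(y,0)=1+\nu_z^2$.
\end{proof}

\begin{prop}[The Jacobi equation on $S_\kappa$]
\label{tower_linear}
Let $F$ be decaying.
\begin{enumerate}[(i)]
\item If $F$ is orthogonal to all translations, then $Lw=F$ has an asymptotically constant solution.
\item If $F\perp\nu_z$, then $Lw=F$ has an asymptotically affine solution.
\item The derivative of the mean curvature of $S_\kappa$ under a variation of $g_\kappa$ through constant metrics is decaying and orthogonal to all translations.
\end{enumerate}
The solutions can be chosen linearly in $F$ and smoothly in parameters.
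\end{prop}

\begin{proof}
In (i) the function $2F/\abs A^2$ belongs to $L^p(\Sph^2)$ for all $p<2$ and is orthogonal to the kernel of $\Delta_{\Sph^2}+2$. The solution orthogonal to this kernel lies in $W^{2,p}\subset C^{2-2/p}$, so interior estimates on the wings show that it is asymptotically constant. It depends smoothly on parameters because $L$, acting from the sum of $e^{-\beta t}C^{j+2,1/2}$ and the functions constant on each wing to $e^{-\beta t}C^{j,1/2}$, is a smooth family of Fredholm operators with three-dimensional kernel.

For (ii) let $w_a$ be $t\nu_a$, cut off to be supported on the wings. Then $Lw_a$ is decaying and orthogonal to $\nu_z$, and $\int\nu_bLw_a=2\pi\sum_j\langle a,p_j\rangle\langle b,p_j\rangle$ is a positive definite form on $\R^2$. Subtracting a suitable $Lw_a$ from $F$ reduces (ii) to (i).

In any constant metric planes are minimal, so $H$ is decaying. Moreover $\int H\nu$ is the sum of the conormal fluxes of the wings, which cancel in opposite pairs. Differentiating at $g_\kappa$, where $H=0$, gives (iii).
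\end{proof}

We call $D(R):=S_\kappa\cap\{0\leq z\leq\pi,\ \abs y\leq R\}$ the \emph{model slab} and set $\norm w_*^2:=\int_{D(R)}\abs{\nabla w}^2+\int_{D(T)}w^2$. Integration along the wings gives
\begin{equation}
\label{growth}
\int_{D(R)\cap\{t\leq\abs y\leq t+1\}}w^2\leq C(1+t)\norm w_*^2 .
\end{equation}

\begin{prop}[Coercivity on a slab]
\label{coercive}
For all large $R$ and all $w\in H^1(D(R))$ orthogonal in $L^2(D(T))$ to the translations,
\[
Q_{D(R)}(w,w)\geq c\norm w_*^2-C\,Q_{D(R)}(w,\nu_z)^2,
\]
with $c,C$ independent of $R$.
\end{prop}

\begin{proof}
On the hemisphere $D(\infty)$ the quantity $Q(w,\nu_z)$ is, up to sign, the integral of $w$ over the equator. Suppose it vanishes. Then the rotational average of $w$ vanishes on the equator, the rest of $w$ has mean zero, and the two parts are $Q$-orthogonal. The first Dirichlet eigenvalue and the first nonzero Neumann eigenvalue of the hemisphere both equal $2$. So $Q(w,w)\geq0$, with equality only for translations.

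If the proposition fails, there are $R_n\to\infty$, convergent $\kappa_n$, and $w_n$ as in the statement with $\norm{w_n}_*=1$ and $Q(w_n,w_n)+nQ(w_n,\nu_z)^2\leq1/n$. Pass to a weak limit $w$, which has finite Dirichlet energy on the hemisphere. By \eqref{growth}, $\int\abs A^2w_n^2\to\int\abs A^2w^2$. Hence $Q(w,\nu_z)=0$ and $Q(w,w)\leq0$, so $w$ is a translation, and so $w=0$. But then $\norm{w_n}_*\to0$.
\end{proof}

\section{The initial surfaces}
\label{sec:initial}

\subsection*{Initial configurations}
We must allow surfaces that are minimal only up to a finite-dimensional error. Let $\cP$ be a compact manifold with boundary, parametrizing smoothly a family of transverse pairs of connected closed embedded surfaces $\Sigma_1,\Sigma_2\subset\Sph^3$, with chosen unit normals and with the components $\Gamma_1,\dots,\Gamma_N$ of $\Gamma:=\Sigma_1\cap\Sigma_2\neq\emptyset$ labeled. We write $W=W_p:=\Sigma_1\sqcup\Sigma_2$, and $\widehat W$ for $W$ cut along $\Gamma$. We assume given a smooth family of spaces $\cK=\cK_p\subset C_c^\infty(W\setminus\Gamma)$ such that
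\begin{equation}
\label{assumptions}
\begin{gathered}
H_W\in\cK,\qquad Q_W\text{ is positive definite on }\cK^\perp,\qquad\text{and}\\
\text{the velocities of $W_p$ give a nondegenerate $L^2$ pairing of $T_p\cP$ with $\cK$.}
\end{gathered}
\end{equation}
In particular for each $f\in L^2(W)$ there is a unique $\phi\perp\cK$ with $L_W\phi=f$ modulo $\cK$.

Near $\Gamma$ let $s$ be the nearest point of $\Gamma$, with $ds$ the oriented element of length. Let $x_1,x_2$ be the signed distances to $\Sigma_2,\Sigma_1$, divided by the sine of the angle of intersection at $s$. Then $W=\{x_1x_2=0\}$, and along $\Gamma$ the round metric $g$ is $dx_1^2+2\kappa(s)dx_1dx_2+dx_2^2+ds^2$, where $\abs\kappa=\abs{\langle\nu_1,\nu_2\rangle}$. Fix $r_0$ so small that these are coordinates on the \emph{tubes} $\{\abs x\leq r_0\}$ and that the members of $\cK$ vanish there. Set $\zeta(x):=\psi(\abs x/r_0)$.

The curve $\Gamma_i$ will receive $m_i$ periods of a tower. We set
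\[
m:=\sum m_i,\qquad \eps:=1/m,\qquad \mu_i:=m_i/m,\qquad \ell_i:=\int_{\Gamma_i}\sqrt{\Lambda(\kappa)}\,ds,
\]
and keep the $\mu_i$ bounded away from $0$. For now we regard $\eps$ and $\mu$ as independent real parameters. All choices below are made smoothly in $(p,\mu)$, and all estimates are uniform in $(p,\mu)$.

\subsection*{Admissible data}
Let $\widehat S:=\{(y,z,s):s\in\Gamma,\ (y,z)\in S_{\kappa(s)}\}$. \emph{Admissible data} consist of the following, smooth in $\eps\in[0,\eps_0]$ for some $\eps_0>0$:
\begin{enumerate}[(a)]
\item diffeomorphisms $\Phi_\eps$ of $\Sph^3$ with $\Phi_0$ the identity; we work in the metric $g_\eps:=\Phi_\eps^*g$;
\item positive functions $\omega=\omega_\eps$ on $\Gamma$ with $\int_{\Gamma_i}\omega\,ds=2\pi\mu_i$; we set $\sigma:=\eps/\omega$;
\item hypersurfaces $\widehat S_\eps\subset\R^2\times\R/2\pi\Z\times\Gamma$ with $\widehat S_0=\widehat S$, which in $\{\abs y\geq T\}$ are graphs over the wings with heights
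\begin{equation}
\label{height}
\sigma^{-1}U(\sigma t,s,\eps)+v(t,z,s,\eps).
\end{equation}
Here $U$ is smooth, $U|_{\eps=0}=0$, $v$ is decaying, and both terms vanish for $\sigma t\geq r_1$, for some $r_1<r_0$.
\end{enumerate}
We identify $\widehat S_\eps$ with $\widehat S$, preserving $s$ and, on the wings, $(t,z)$. A \emph{phase} is an $\R/2\pi\Z$-valued solution of $d\varphi=ds/\sigma$. Phases always exist locally on $\Gamma$. When the $m_i=\mu_i/\eps$ are integers they exist globally and form an $N$-torus. Each phase determines the surface
\begin{equation}
\label{initial}
M:=\{(x,s):(x/\sigma,\varphi(s),s)\in\widehat S_\eps\}\ \text{ in the tubes},\qquad M:=W\ \text{ outside}.
\end{equation}
For small $\eps$ and a global phase $M$ is closed, connected, and embedded, with $\chi(M)=\chi(W)-2m$.

Each point of $\widehat S_\eps$ satisfies $z=\varphi(s)$ for exactly one local phase, so the geometric quantities of the surfaces $M$ in the tubes become functions on $\widehat S_\eps$. For a fixed phase, $(y,z)$ are local coordinates on $\Sph^3$, with
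\begin{equation}
\label{rescale}
dx=\sigma(dy+\sigma'y\,dz),\qquad ds=\sigma\,dz,\qquad d\log\sigma=\sigma'dz,
\end{equation}
and differentiation in $z$ acts on functions of $(y,z,s)$ as $\partial_z+\sigma\partial_s$. Thus $\sigma^{-2}g_\eps$ extends smoothly to $\eps=0$, where it equals $g_{\kappa(s)}$. Likewise $\Hin:=\sigma H$ extends smoothly to $\eps=0$, where it vanishes. Both depend on $\omega$ only through $\sigma$ and its derivatives, and smoothly so.

Let $\Hout$, a function on $\widehat W$, be the $g_\eps$ mean curvature of the surface obtained from $\widehat W$ by replacing its collars with the graphs of $U$. In the coordinates $(x,s)$ a wing of $M$ is the graph of $U+\sigma v$. The first derivatives of $\sigma v$ are decaying, and its second derivatives are $\sigma^{-1}$ times decaying functions. Since the mean curvature operator is quasilinear, on the wings
\begin{equation}
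\label{structure}
\Hin=\sigma\Hout(\sigma t,s,\eps)+(\text{a decaying function of }(t,z,s,\eps)).
\end{equation}
The same holds for $\sigma A$. It also holds, with smooth dependence, if $g_\eps$ is varied with a further parameter.

\subsection*{A conservation law}
On the slice $S_{s,\eps}$ of $\widehat S_\eps$ over $s$ consider the form $\Omega:=\sqrt{\det g_\eps}\,dy_1\wedge dy_2$, the determinant being taken in the coordinates $(x,s)$. It is decaying, since $dy_1\wedge dy_2=\pm\partial_zv\,dt\wedge dz$ on the wings. We orient the slices so that $\Omega=\nu_z\,dA$ when $\eps=0$. The function
\[
P(s,\eps):=\omega^{-2}\int_{S_{s,\eps}}ds(\nu)\,\Omega
\]
is smooth up to $\eps=0$, where it equals $\Lambda(\kappa)/\omega_0^2$ by Proposition \ref{defect}. We claim that
\begin{equation}
\label{flux}
\int_{S_{s,\eps}}\Hin\,\Omega=-\eps\,\omega\,\partial_sP .
\end{equation}
Indeed let $f(s)$ be supported in a short arc, let $M_\alpha$ be the surface with phase $\varphi+\alpha$, and let $Y$ be the velocity of this family. The integral $\int_{M_\alpha}f$ over the tube is $2\pi$-periodic in $\alpha$, so the first variation formula gives
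\[
0=\int_0^{2\pi}\!\!\int_{M_\alpha}\bigl(f'\,ds(\nu)-fH\bigr)Y\,dA\,d\alpha .
\]
Now $Y\,dA\,d\alpha$ is the pullback of the volume form under $(y,z,s)\mapsto(\sigma y,s)$, which is $\pm\sigma^2\Omega\wedge ds$. Hence $\int\bigl(\eps^2Pf'-f\sigma\int\Hin\Omega\bigr)ds=0$ for all $f$, which is \eqref{flux}.

\subsection*{Approximation to high order}

\begin{prop}[Data of order $K$]
\label{formal}
For every $K\geq1$ there are admissible data, with $\omega_0=2\pi\mu_i\sqrt{\Lambda(\kappa)}/\ell_i$ on $\Gamma_i$, such that
\begin{equation}
\label{order}
\Hout=O(\eps^K)\text{ modulo }\cK,\qquad \Hin=O(\eps^K),\qquad \partial_sP=O(\eps^K).
\end{equation}
\end{prop}

We read \eqref{order} as the vanishing of Taylor coefficients in $\eps$. By \eqref{structure} the corresponding bounds then hold uniformly, with all derivatives in $(y,z,s)$ for $\Hin$.

\begin{proof}
For $K=1$ take $\Phi_\eps$ the identity and $\omega=\omega_0$, and multiply the heights of $\widehat S$ by $\zeta(\sigma t)$. Now assume \eqref{order}, and let $f$ on $\widehat W$ and $F$ on $\widehat S$ be the coefficients of $\eps^K$ in $\Hout$ and $\Hin$. By \eqref{structure} $F$ is decaying, and by \eqref{flux} it is orthogonal to $\nu_z$ on every slice. We make four changes to the data. Each is of order $\eps^K$, so preserves \eqref{order} and alters $f$ and $F$ through the linearizations at $\eps=0$.

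First, solve $Lw=-F$ on each slice by Proposition \ref{tower_linear}(ii). Displace the slices by $\eps^K\zeta(\sigma y)w$ times a fixed vector field which has normal component $1$ on $\widehat S$ and which points in the height direction on the wings. The height changes by $\eps^K\zeta(\sigma t)(b_1(s)t+b_0(s))$ plus a decaying term. So $U$ changes by $\eps^K\zeta(x)(b_1x+b_0\sigma)$, and the data remain admissible. Now $F=0$. The coefficient $f$ may have changed, but we note that it would not have if $w$ were asymptotically constant.

Second, solve $L_W\phi=-f$ modulo $\cK$. As $f$ is bounded, $\phi\in C^1(W)$. Differentiating along $\Gamma$, and then using the equation for the remaining derivatives, we see that $\phi$ is smooth on $\widehat W$. With $x$ the signed coordinate across $\Gamma$ in either sheet, set
\[
\phi_2:=\zeta(x)\bigl(\phi-\phi|_{x=0}-x\,\partial_x\phi|_{x=0}\bigr),\qquad \phi_1:=\phi-\phi_2\in C^\infty(W).
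\]
Add to $U$ the displacement with normal component $\eps^K\phi_2$, cutting off the resulting change of height near $t=T$. Since $\phi_2=O(x^2)$, that change is $O(\eps^{K+1})$ for bounded $t$ and does not affect $F$. Choose a vector field $V$ on $\Sph^3$ with normal component $\phi_1$ on $W$, and normal to $W$ outside the tubes; near $\Gamma$ one can take $V=V_1(x_2,s)\partial_{x_1}+V_2(x_1,s)\partial_{x_2}$. Precompose $\Phi_\eps$ with the flow of $V$ for time $\eps^K$. Since $H_W=0$ in the tubes, the two operations add $L_W\phi$ to $f$, and now $f\in\cK$. They replace $F$ by $F_V$, the derivative of the mean curvature of $S_{\kappa(s)}$ under the constant variation $(\mathcal L_Vg)|_{(0,s)}$ of the metric.

Third, by items (i) and (iii) of Proposition \ref{tower_linear} there is an asymptotically constant $w_V$ with
\begin{equation}
\label{corrector}
Lw_V=-F_V .
\end{equation}
Repeating the first step with $w_V$ restores $F=0$ and leaves $f$ unchanged.

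Fourth, replace $\omega$ by $\omega+\eps^K\dot\omega$, keeping $\widehat S_\eps$ fixed. The new scale $\tilde\sigma$ differs from $\sigma$ by $O(\eps^{K+1})$, and $U$ becomes $(\tilde\sigma/\sigma)U(\sigma x/\tilde\sigma,s,\eps)=U+O(\eps^{K+1})$. So $f$ and $F$ are unchanged. The coefficient $P_K$ of $\eps^K$ in $P$ changes by $-2P_0\dot\omega/\omega_0$, where $P_0$ is a positive constant on each $\Gamma_i$. Take $\dot\omega=\omega_0(P_K-c_i)/(2P_0)$, with the constant $c_i$ chosen so that $\int_{\Gamma_i}\dot\omega=0$. Then \eqref{order} holds with $K+1$.
\end{proof}

We henceforth use these data, with $K$ a large integer fixed in the proof of Proposition \ref{reduction}. The surfaces \eqref{initial} with a global phase are our \emph{initial surfaces}. As $m\to\infty$ they converge to $W$ as varifolds, and smoothly away from $\Gamma$.

\begin{prop}[Area of the initial surfaces]
\label{area}
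In the metric $g_\eps$
\[
\abs M=\abs W_g-\frac{\eps}{4\pi^2}\sum_i\frac{\ell_i^2}{\mu_i}+O\bigl(\eps\norm{H_W}+\eps^{3/2}\bigr).
\]
\end{prop}

\begin{proof}
We have $\abs W_{g_\eps}=\abs W_g+O(\eps\norm{H_W}+\eps^2)$, so it suffices to compare $M$ and $W$ in the tubes, in the metric $g_\eps$. Let $R:=\eps^{-1/4}$. In $\{\abs y\leq R\}$, summing over periods and using \eqref{rescale}, the difference of the areas is
\[
\frac1{2\pi}\int_\Gamma\sigma\bigl(\abs{S_\kappa\cap\{\abs y\leq R\}}-8\pi R\bigr)ds+O(\eps^2R^2).
\]
In the rest of the tubes $W$ is $g$-minimal, and $M$ is, up to an exponentially small error, the graph of $U=O(\eps)$. So only the boundary term of the first variation contributes at order $\eps$, and the difference is $-\int_\Gamma\sigma\sum_j\langle\mathbf b_j,\mathbf d_j\rangle ds+O(\eps^2R)$. By Proposition \ref{defect} the total is $-\frac1{2\pi}\int_\Gamma\sigma\Lambda\,ds+O(\eps^{3/2})$. It remains to insert $\sigma=\eps/\omega_0+O(\eps^2)$.
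\end{proof}

\section{The linearized equation}
\label{sec:linear}

Let $M$ be an initial surface, and write $L=L_M$ and $Q=Q_M$. Let $\eps Z^i$ be the velocity of $M$ when a constant is added to the phase on $\Gamma_i$, and set $Z:=\sum Z^i$. The function $Z^i$ is supported in the $i$th tube. On $\widehat S_\eps$ the function $Z$ is decaying and smooth up to $\eps=0$, where it equals $-\nu_z/\omega_0$. Differentiating $H$ in the phase and using \eqref{order}, we get
\begin{equation}
\label{LZ}
LZ^i=O(\eps^{K-2}),\qquad c\eps\leq\norm{Z^i}^2\leq C\eps .
\end{equation}
Since $M=W$ outside the tubes, we may define $\cN:=\cK\oplus\operatorname{span}\{Z^1,\dots,Z^N\}\subset C^\infty(M)$.

\begin{prop}[Uniform invertibility modulo $\cN$]
\label{gap}
Let $K\geq4$. For all large $m$ we have $\norm u\leq C\norm{Lu-h}$ whenever $u\perp\cN$ and $h\in\cN$.
\end{prop}

\begin{proof}
Otherwise there is a sequence along which $\eps\to0$, $(p,\mu)$ converges, $\norm u=1$, and $\norm{Lu-h}\to0$.

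\emph{Step 1: away from $\Gamma$.}
By \eqref{LZ} the components of $h$ along the $Z^i$ tend to $0$. Let $\phi_0\in C^\infty(W)$ be such that $L_W\phi_0$ vanishes near $\Gamma$. Choose $V$ with normal component $\phi_0$ as in the proof of Proposition \ref{formal}, and set $\phi:=\langle V,\nu\rangle+\sigma\zeta w_V$ on $M$. In the tubes $L\langle V,\nu\rangle$ is, up to $O(\eps^{K-2})$, the derivative of $H$ as $g_\eps$ is pulled back by the flow of $V$. So \eqref{rescale}, \eqref{structure}, and \eqref{corrector} give there
\[
L\langle V,\nu\rangle=L_W\phi_0+\sigma^{-1}F_V+O(\eps+e^{-\abs y/2}),\qquad
L(\sigma\zeta w_V)=-\sigma^{-1}F_V+O(\eps+e^{-\abs y/2}).
\]
Outside the tubes $L\phi=L_W\phi_0+O(\eps)$. Hence $\norm{L\phi-L_W\phi_0}=O(\sqrt\eps)$, and so
\[
\int uL_W\phi_0=\int h\phi+o(1).
\]
By \eqref{assumptions} the space $L_W^{-1}\cK$ is complementary to $\cK^\perp$. For $\phi_0$ in this space the left side vanishes, and we conclude that $\norm h\to0$, so $\norm{Lu}\to0$. Every $f\in C_c^\infty(W\setminus\Gamma)$ equals some $L_W\phi_0$ modulo $\cK$, so $\int uf\to0$. By interior estimates
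\begin{equation}
\label{outer}
u\to0\quad\text{in }L^2\text{ on compact subsets of }W\setminus\Gamma .
\end{equation}

\emph{Step 2: slabs.}
Lift $z=\varphi(s)$ to a real variable and, for a small fixed $r>0$, divide $M\cap\{\eps\abs y\leq r\}$ into the $2m$ slabs $D_j:=\{j\pi\leq z\leq(j+1)\pi\}$, indexed cyclically along each $\Gamma_i$. On $D_j$ the variable $s$ is within $O(\eps)$ of some $s_j$. We identify $D_j$ with the model slab $D(r/\eps)$ for $\kappa(s_j)$, or its mirror image, by a map which preserves $(t,z)$ on the wings and is $O(\eps)$-close to the identity elsewhere. By \eqref{rescale} and \eqref{structure}, with $g_0$ and $A_0$ denoting here the induced metric and second fundamental form of the model,
\begin{equation}
\label{comparison}
\begin{gathered}
\sigma(s_j)^{-2}g_\eps|_M=g_0+O(\eps(1+\abs y)),\qquad
\sigma(s_j)^2(\abs A^2+2)=\abs{A_0}^2+O(\eps e^{-\abs y/2}+\eps^2),\\
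Z=-\nu_z/\omega_0(s_j)+O(\eps e^{-\abs y/2})\quad\text{in }C^1 .
\end{gathered}
\end{equation}
We transplant $\nu_a$ and the norm $\norm\cdot_*$ from the model, writing $\norm\cdot_j$ for the latter, and we set $Q_j:=Q_{D_j}$. On the model $\nu_a$ is a Jacobi field with decaying gradient, and it satisfies the Neumann condition on $\{z=0\}\cup\{z=\pi\}$. So \eqref{growth} and \eqref{comparison} give
\begin{equation}
\label{slab_bounds}
\begin{gathered}
\abs{Q_j(w,w')}\leq C\norm w_j\norm{w'}_j,\qquad
\abs{Q_j(w,\nu_a)}\leq C\sqrt\eps\,\abs a\norm w_j,\qquad
\abs{Q_j(\nu_a,\nu_a)}\leq C\eps\abs a^2,\\
\int_{D_j\cap\{\eps\abs y\leq\eta\}}w^2\leq C\eta^2\norm w_j^2\qquad(\eps\leq\eta\leq r).
\end{gathered}
\end{equation}
They also show that $Q_j$ differs from the model form by at most $Cr\norm w_j\norm{w'}_j$. We fix $r$ so small that Proposition \ref{coercive} yields
\begin{equation}
\label{slab_coercive}
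Q_j(w,w)\geq c\norm w_j^2-C\,Q_j(w,Z)^2
\end{equation}
for all $w$ orthogonal in $L^2(D(T))$ to the translations.

On $D_j$ we write, uniquely, $u=w_j+\nu_{a_j}+c_jZ$ with $w_j$ orthogonal in this sense. Then $\eps^2\sum c_j^2\leq C\norm u^2$. We subtract multiples of the $Z^i$ from $u$ so that $c_j=0$ for one slab on each $\Gamma_i$. This does not decrease $\norm u$, and we renormalize to $\norm u=1$. By \eqref{LZ} and the decay of $Z$ we still have $\norm{Lu}\to0$ and \eqref{outer}. Set
\[
\delta_j:=\abs{c_{j+1}-c_j},\qquad
\mathcal A:=\eps\sum\abs{a_j}^2,\qquad
\mathcal B:=\sum\norm{w_j}_j^2,\qquad
\mathcal D:=\sum\delta_j^2 .
\]
Then $\eps^2\sum c_j^2\leq C\mathcal D$, and so \eqref{outer} and \eqref{slab_bounds} imply
\begin{equation}
\label{lower}
1\leq C(\mathcal A+\mathcal B+\mathcal D)+o(1).
\end{equation}
For fixed $\eta\in(0,r]$, on $D_j\cap\{\eta/2\leq\eps\abs y\leq\eta\}$ we have $\int\nu_a^2\geq c\eps\eta\abs a^2$, while $Z$ is exponentially small. Thus \eqref{outer} and \eqref{slab_bounds} also give, with $C$ independent of $\eta$,
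\begin{equation}
\label{trace}
\mathcal A\leq C\eta\mathcal B+o(1).
\end{equation}

\emph{Step 3: two test functions.}
Since $\norm{L(u-c_jZ)}$ is bounded,
\begin{equation}
\label{test}
Q(u-c_jZ,\phi)=O(\eps)\qquad\text{whenever }\norm\phi\leq C\eps .
\end{equation}
First let $\phi\geq0$ be a bump function of height $1$ and width comparable to $\eps$, supported in $D_j\cup D_{j+1}$ and centered at a point of $D_j\cap D_{j+1}$ with $\abs y\leq T$. The conormal derivative of $\nu_z$ does not vanish on the equator, so $\abs{Q_{j+1}(Z,\phi)}\geq c$. On $D_l$ we have $u-c_jZ=w_l+\nu_{a_l}+(c_l-c_j)Z$. Therefore \eqref{slab_bounds} and \eqref{test} give $\delta_j\leq C\eps+C\sum_{l=j}^{j+1}(\norm{w_l}_l+\sqrt\eps\abs{a_l})$, whence
\begin{equation}
\label{jumps}
\mathcal D\leq C(\mathcal A+\mathcal B+\eps).
\end{equation}

Next let $\vartheta_j(z)$ be the piecewise linear partition of unity which differs from the indicator functions of the intervals $[j\pi,(j+1)\pi]$ only within distance $\eps$ of $\pi\Z$. On these transition strips $\abs Z\leq C\eps e^{-\abs y/2}$, by \eqref{comparison}. Hence
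\begin{equation}
\label{strip}
\norm{\vartheta_jZ-\mathbf 1_{D_j}Z}_l\leq C\sqrt\eps\qquad(\abs{l-j}\leq1).
\end{equation}
We use \eqref{test} with $\phi=\vartheta_jZ$. The region $\{\eps\abs y>r\}$ is negligible, because $Z$ is exponentially small there and $\norm{\nabla u}\leq C/\eps$. We obtain
\[
\abs{Q_j(w_j,Z)}\leq C\eps+C\sqrt\eps\sum_{\abs{l-j}\leq1}(\norm{w_l}_l+\abs{a_l}+\delta_l).
\]
With \eqref{slab_coercive} and \eqref{jumps} it follows that
\begin{equation}
\label{sum_coercive}
\sum Q_j(w_j,w_j)\geq c\mathcal B-C(\mathcal A+\eps).
\end{equation}

\emph{Step 4: the energy identity.}
Let $\vartheta:=\sum c_j\vartheta_j$ and $u':=u-\vartheta Z$. Since $\norm{\vartheta Z}\leq C$, integration by parts and \eqref{LZ} give
\[
Q(u',u')=Q(u,u-2\vartheta Z)+\int\bigl(\abs{\nabla\vartheta}^2Z^2-\vartheta^2ZLZ\bigr)\leq C\eps\mathcal D+o(1).
\]
The complement of the slabs contributes at least $-o(1)$ to $Q(u',u')$, by \eqref{outer}. On $D_j$ we have $u'=w_j+\nu_{a_j}+e_j$, where $\norm{e_j}_j\leq C\sqrt\eps(\delta_{j-1}+\delta_j)$ by \eqref{strip}. So, with $\tau_j:=\abs{a_j}+\delta_{j-1}+\delta_j$, the bounds \eqref{slab_bounds} give
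\[
Q_j(u',u')\geq Q_j(w_j,w_j)-C\sqrt\eps\,\tau_j\norm{w_j}_j-C\eps\tau_j^2 .
\]
Summing, and using \eqref{jumps} and \eqref{sum_coercive}, we find $\mathcal B\leq C\mathcal A+o(1)$. By \eqref{trace} with $\eta$ small, $\mathcal A$ and $\mathcal B$ tend to $0$. So does $\mathcal D$, by \eqref{jumps}, and this contradicts \eqref{lower}.
\end{proof}

\section{Sums of minimal surfaces}
\label{sec:sums}

\subsection*{Reduction to finite dimensions}
For given $m_1,\dots,m_N$ let $\cX$ be the space of pairs $\xi=(p,\varphi)$ with $p\in\cP$ and $\varphi$ a global phase. It is a torus bundle over $\cP$, and so compact.

\begin{prop}[The corrected family]
\label{reduction}
For all large $m$ there is a smooth family $(M_\xi)_{\xi\in\cX}$ of closed embedded surfaces in the round $\Sph^3$, each the image under $\Phi_\eps$ of a normal graph over an initial surface, with the same limits and the same area expansion as the initial surfaces. With $\cN_\xi$ transplanted to $M_\xi$, the following hold.
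\begin{enumerate}[(i)]
\item The mean curvature of $M_\xi$ belongs to $\cN_\xi$.
\item The form $Q_{M_\xi}$ is nondegenerate on $\cN_\xi^\perp$.
\item The velocities of the family give a nondegenerate pairing of $T_\xi\cX$ with $\cN_\xi$.
\item If $\xi$ is an interior critical point of $\xi\mapsto\abs{M_\xi}$, then $M_\xi$ is minimal, and every minimal surface sufficiently close to it is $M_{\xi'}$ for some $\xi'$ close to $\xi$.
\end{enumerate}
\end{prop}

\begin{proof}
In the metric $\eps^{-2}g_\eps$ the initial surfaces have uniformly bounded geometry, embedded tubular neighborhoods of uniform width, and area $O(\eps^{-2})$. We use the Sobolev norms of this metric, in which the orthogonal projection onto $\cN$ is uniformly bounded. By \eqref{order} the mean curvature is $O(\eps^{K-1})$ in $H^2$, modulo $\cN$. The compression of the Jacobi operator to $\cN^\perp$ is self-adjoint, so by Proposition \ref{gap} and elliptic estimates it has an inverse $H^2\to H^4$ of norm $O(\eps^{-2})$. The nonlinear part of the mean curvature of a normal graph maps the ball of small radius $\rho$ in $H^4$ to $H^2$ with Lipschitz constant $C\rho$. For $K\geq7$ the contraction principle therefore gives a unique $u_\xi\perp\cN_\xi$ in the ball of radius $\eps^3$ whose graph satisfies (i). It obeys $\norm{u_\xi}_{H^4}=O(\eps^{K-3})$ and is smooth in $\xi$.

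For large $K$ this bound gives embeddedness and the statements on limits and area. With Proposition \ref{gap} it also gives (ii). A derivative in $\xi$ of the coefficients of the equation costs at most a fixed power of $\eps^{-1}$, so differentiating the equation yields $\partial_\xi u_\xi=O(\eps^{K-K_0})$ with $K_0$ independent of $K$.

Consider the pairing in (iii) for the images under $\Phi_\eps$ of the initial surfaces. The phase directions have velocities $\eps Z^i$, which are orthogonal to $\cK$. The $p$ directions, with the phase held fixed at a point of each $\Gamma_i$, have bounded velocities, which outside the tubes tend to those of $W_p$. By \eqref{assumptions} and \eqref{LZ} the matrix of the pairing is block triangular, with inverse $O(\eps^{-2})$. We fix $K$ so large that the contribution of $u_\xi$ and $\partial_\xi u_\xi$ to this matrix is $o(\eps^2)$. This proves (iii).

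At a critical point $H$ is orthogonal to all the velocities, so $H=0$ by (i) and (iii). Finally, write a surface $M'$ close to $M_\xi$ as the graph of a function $u(M',\xi')$ over the initial surface with parameter $\xi'$. The projection of $u(M',\xi')$ to $\cN_{\xi'}$ vanishes at $(M_\xi,\xi)$. Its $\xi'$ derivative there is minus the above matrix, up to $o(\eps^2)$. So $u(M',\xi')\perp\cN_{\xi'}$ for some $\xi'$ near $\xi$. If $M'$ is minimal, uniqueness in the ball gives $M'=M_{\xi'}$.
\end{proof}

\subsection*{Crests}
By a \emph{crest} we mean a nonempty compact set $\crest$ of closed embedded minimal surfaces in $\Sph^3$, all with the same genus, the same area $a$, and the same value $d$ of index plus nullity, such that
\begin{enumerate}[(C1)]
\item every minimal surface of area $a$ sufficiently close to a member of $\crest$ belongs to $\crest$; and
\item every member of $\crest$ is the center of a smooth family of surfaces of area at most $a$, parametrized by a $d$-dimensional ball, whose velocities at the center are linearly independent.
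\end{enumerate}
A crest is $SO(4)$-invariant, because for $\Sigma\in\crest$ the set $\{\rot:\rot\Sigma\in\crest\}$ is open and closed.

\begin{prop}[Nondegenerate orbits are crests]
\label{orbits}
If $\Sigma$ is nondegenerate modulo rotations, then its $SO(4)$ orbit is a crest.
\end{prop}

\begin{proof}
By the implicit function theorem the minimal surfaces near $\Sigma$ lie in a manifold whose dimension is the nullity of $\Sigma$. The orbit has the same dimension, so fills this manifold near $\Sigma$, proving (C1). For (C2) take the graphs over $\Sigma$ of small functions in the negative eigenspace of $Q_\Sigma$, and apply rotations from a slice transverse to the stabilizer of $\Sigma$.
\end{proof}

\begin{prop}[Configurations near the minimizing pairs]
\label{configurations}
Let $\crest_1,\crest_2$ be disjoint crests, with areas $a_1,a_2$, and let $\crest_*$ be the set of minimizers of $\cE$ on $\crest_1\times\crest_2$. There is a compact manifold with boundary $\cP$ of transverse pairs, containing $\crest_*$ in its interior, with spaces $\cK_p$ satisfying \eqref{assumptions}, such that $\abs{W_p}\leq a_1+a_2$ on $\cP$, with equality only if $W_p\in\crest_1\times\crest_2$.
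\end{prop}

\begin{proof}
By Proposition \ref{minimizers}, $\crest_*$ is a compact set of transverse pairs. Let $d_j$ be the value of $d$ on $\crest_j$. For a pair $W=\Sigma_1\sqcup\Sigma_2$ near $\crest_*$ let $E_W$ be spanned by the first $d_j$ eigenfunctions of $-L_{\Sigma_j}$, $j=1,2$. On $\crest_*$ these eigenvalues are nonpositive and the others are uniformly positive. For $x\in\Sigma_1$ set
\[
\chi_W(x):=\psi\Bigl(\delta^{-2}\int_{\Sigma_2}\psi\bigl(\delta^{-2}\abs{x-x'}_{\R^4}^2\bigr)dx'\Bigr),
\]
and define $\chi_W$ symmetrically on $\Sigma_2$. For small $\delta$ this function vanishes near $\Gamma$ and equals $1$ at distance at least $\delta$ from the other surface. Let $\cK_W:=\chi_WE_W$. If $u\perp\cK_W$, the projection of $u$ to $E_W$ has norm $o(1)\norm u$ as $\delta\to0$. So we can fix $\delta$ such that, on and near $\crest_*$, the space $\cK_W$ has dimension $d_1+d_2$ and $Q_W$ is positive definite on $\cK_W^\perp$.

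In a chart of $C^{j+2,1/2}$ normal graphs over a point of $\crest_*$, both $H_W$ and $\cK_W$ depend smoothly on $W$, with values in $C^{j,1/2}$. At the center $L_W$ maps $\cK_W^\perp$ isomorphically to the quotient by $\cK_W$. By the implicit function theorem and elliptic regularity, $\{W:H_W\in\cK_W\}$ is near $\crest_*$ a smooth manifold of smooth pairs. Along $\crest_*$ its tangent space is $L_W^{-1}\cK_W$, which is complementary to $\cK_W^\perp$. Hence \eqref{assumptions} holds on any sufficiently small compact neighborhood $\cP$ of $\crest_*$ in this manifold.

Let $W_*\in\crest_*$, and let $W^\tau$ be the product of the two families given by (C2). The form $Q_{W_*}$ is nonpositive on the space of their velocities, so that space is complementary to $\cK_{W_*}^\perp$. By the implicit function theorem, for each $W\in\cP$ near $W_*$ some $W^\tau$ is the graph over $W$ of a small function $u\perp\cK_W$. The first variation of area in the direction $u$ vanishes, and the second is $Q_W(u,u)+\int H_W^2u^2$. Thus
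\[
a_1+a_2\geq\abs{W^\tau}\geq\abs W+c\norm u_{H^1}^2 .
\]
If $\abs W=a_1+a_2$, then $W=W^\tau$, so its components have areas $a_1$ and $a_2$. Moreover $W$ is then a local maximum of area on our manifold, so it is minimal by \eqref{assumptions}. By (C1) it belongs to $\crest_1\times\crest_2$. We shrink $\cP$ so that these conclusions hold throughout.
\end{proof}

\begin{thm}[Sums of crests]
\label{thm:crests}
Let $\crest_1,\crest_2$ be disjoint crests, with areas $a_1,a_2$, and let $\cE_*>0$ be the minimum of $\cE$ on $\crest_1\times\crest_2$. For every sufficiently large $\gamma$ there is a crest $\crest^\gamma$ of genus $\gamma$ and area
\[
a_1+a_2-\frac{\cE_*^2}{4\pi^2\gamma}+o(1/\gamma).
\]
Every sequence $M_\gamma\in\crest^\gamma$ with $\gamma\to\infty$ has a subsequence converging to a minimizing pair, as varifolds and smoothly away from the intersection.
\end{thm}

\begin{proof}
Take $\cP$ from Proposition \ref{configurations}. Pass to the finite cover on which unit normals are chosen and the components of $\Gamma$ are labeled, and then to a component containing a minimizing pair $p_0$. For each large $m$ choose integers $m_i$ with sum $m$ and $m_i/m\to\mu_i^*:=\ell_i(p_0)/\cE_*$. If $\gamma_j$ is the genus of $\crest_j$, the surfaces $M_\xi$ have genus $\gamma=\gamma_1+\gamma_2+m-1$, so every large genus occurs. By the Cauchy--Schwarz inequality
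\begin{equation}
\label{CS}
\mathcal F(p):=\sum_i\frac{\ell_i(p)^2}{\mu_i^*}\geq\Bigl(\sum_i\ell_i(p)\Bigr)^2,
\qquad\text{while}\quad\mathcal F(p_0)=\cE_*^2 .
\end{equation}

Let $\cX_*$ be the set where $\abs{M_\xi}$ attains its maximum on $\cX$. Consider any sequence $\xi=(p,\varphi)\in\cX_*$ with $m\to\infty$ and $p\to p_*$. Proposition \ref{area}, applied at $p_0$ and at $p$, gives
\[
a_1+a_2-\frac{\eps\,\cE_*^2}{4\pi^2}+o(\eps)\leq\abs{M_\xi}
=\abs{W_p}-\frac{\eps\,\mathcal F(p_*)}{4\pi^2}+O(\eps\norm{H_{W_p}})+o(\eps).
\]
Since $\abs{W_p}\leq a_1+a_2$, we first get $\abs{W_{p_*}}=a_1+a_2$. So $W_{p_*}\in\crest_1\times\crest_2$ and $H_{W_p}\to0$. The same inequality then gives $\mathcal F(p_*)\leq\cE_*^2$, and by \eqref{CS} $W_{p_*}$ is a minimizing pair and equality holds. This proves the assertions on area and convergence for the surfaces $M_\xi$ with $\xi\in\cX_*$. It also shows that for large $m$ the set $\cX_*$ lies in the interior of $\cX$, so these surfaces are minimal by Proposition \ref{reduction}(iv).

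It remains to find a crest among them. They form a compact set, which satisfies (C1) by Proposition \ref{reduction}(iv). Let $\xi_0\in\cX_*$. By item (ii) of that proposition $\cN_{\xi_0}^\perp=E^-\oplus E^+$, where $Q$ is negative definite on the finite-dimensional space $E^-$ and positive definite on $E^+$. For $\xi$ near $\xi_0$ project $E^-$ to a subspace $E^-_\xi$ of $\cN_\xi^\perp$. By item (i) the first variation of the area of $M_\xi$ vanishes on $E_\xi^-$, and the second variation is negative there. So the graphs over $M_\xi$ of small elements of $E_\xi^-$ have area at most $\abs{M_\xi}\leq\abs{M_{\xi_0}}$. By item (iii) these graphs form a family of dimension $\dim\cX+\dim E^-$ with independent velocities at $M_{\xi_0}$. The velocities span a complement of $E^+$ on which $Q\leq0$. Therefore
\[
d(M_{\xi_0})=\dim\cX+\dim E^-,
\]
and (C2) holds. By nondegeneracy this number is locally constant on $\cX_*$. We let $\crest^\gamma$ consist of the $M_\xi$, $\xi\in\cX_*$, for which it takes one chosen value.
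\end{proof}

\subsection*{Proof of Theorem \ref{thm:two}}
The orbits of $\Sigma_1$ and $\Sigma_2$ are disjoint, and by Proposition \ref{orbits} they are crests. Apply Proposition \ref{minimizers} and Theorem \ref{thm:crests}.
\qed

\subsection*{Proof of Theorem \ref{thm:sums}}
Order the surfaces so that $\Sigma_1$ and $\Sigma_2$ are not congruent, and metrize the convergence of varifolds of mass at most $1+\sum\abs{\Sigma_i}$. Let $\mathcal V_j$ be the compact set of varifolds $\sum_{i\leq j}\rot_i\Sigma_i$ with $\rot_i\in SO(4)$. We claim that, for $2\leq j\leq n$ and $\delta>0$, there is a crest of every sufficiently large genus whose members all lie within $\delta$ of $\mathcal V_j$.

For $j=2$ this follows from Proposition \ref{orbits} and Theorem \ref{thm:crests}. Given the claim for $j<n$, choose a crest within $\delta/2$ of $\mathcal V_j$ whose genus exceeds that of $\Sigma_{j+1}$. It is disjoint from the orbit of $\Sigma_{j+1}$, so Theorem \ref{thm:crests} applies to these two crests. Taking the metric to be induced by a norm, as we may, we obtain the claim for $j+1$.

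The case $j=n$ lets us choose $M_\gamma$, for all large $\gamma$, with distance from $\mathcal V_n$ tending to $0$. The theorem follows from the compactness of $\mathcal V_n$.
\qed

\subsection*{Proof of Corollary \ref{cor:areas}}
Let $\mathfrak A$ be the set of areas of crests of positive genus, and $\mathfrak A^{(n)}$ its $n$th derived set. Apply Theorem \ref{thm:crests} to such a crest and the crest of great spheres. Since $\cE_*>0$, we get $\mathfrak A+4\pi\subset\mathfrak A^{(1)}$. Taking derived sets gives $\mathfrak A^{(n)}+4\pi\subset\mathfrak A^{(n+1)}$ for all $n$. The Clifford tori show that $2\pi^2\in\mathfrak A$, and the corollary follows by induction.
\qed

\end{document}
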